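\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
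\DeclareMathOperator{\supp}{supp}

\title[Index and total curvature in dimension seven]{Morse index and total curvature of minimal hypersurfaces in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that complete two-sided minimal hypersurfaces in $\R^7$ with finite Morse index have finite total curvature. This was known in $\R^n$ for $n\le 6$ and is false for $n\ge 8$. For properly embedded hypersurfaces, we show that the index and the total curvature agree up to a universal factor.

The second result rests on the scale-invariant Schoen--Simon--Yau inequality in $\R^7$, which we also establish. In closed seven-manifolds, we bound the total curvature and all Betti numbers of an embedded minimal hypersurface linearly by its index plus its area.
\end{abstract}

\maketitle

\section{Introduction}

The Morse index and the total curvature $\int_\Sigma|A|^{n-1}$ are two basic scale-invariant measures of the complexity of a minimal hypersurface $\Sigma\subset\R^n$. The second controls the first in every dimension \cite{FC85,Tys89,BB90}. The converse depends on $n$: it contains the stable Bernstein problem, and it fails for $n\ge8$ \cite{HS85}. For $n=3$, finite index implies finite total curvature \cite{FC85,Gul86}, and the two quantities are comparable \cite{CM23}. For $4\le n\le7$, Tysk \cite{Tys89} obtained finiteness assuming Euclidean area growth. Fern\'andez-Real, Florit-Simon and Serra \cite{FFS26} recently recovered the resulting description of the ends by an improvement of flatness in annuli. As they recall \cite[Remark 2.7]{FFS26}, the area assumption is expected to be unnecessary, and it was removed for $n=4,5,6$ in \cite{CL24,CLMS24,Maz24}.

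This paper concerns the last dimension, $n=7$, where there are two separate difficulties.

The first is to dispense with the area bound. Hong, Li and Wang \cite{HLW26} did so for stable hypersurfaces, with a proof whose algebraic part is verified by computer. For a hypersurface which is stable only outside a compact set, their theorem shows that $|A|$ decays like the inverse of the distance. This alone does not give Euclidean area growth. The finite index case is listed as open in \cite{Li26}, and we are not aware of a later solution.

The second appears when one asks for a quantitative statement. The Schoen--Simon--Yau inequality \cite{SSY75} for stable hypersurfaces,
\begin{equation}\label{eq:SSYp}
\int_\Sigma|A|^p\chi^p\le C\int_\Sigma|\nabla\chi|^p,\qquad 4\le p<4+\sqrt{8/(n-1)},
\end{equation}
stops at $p\approx5.15$ when $n=7$, short of the scale-invariant exponent $p=6$. The curvature estimates available in this dimension \cite{SS81,Bel25,HLW26} are proved by other means.

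We overcome both difficulties with one tool: a family of divergence identities weighted by a positive solution of
\[
\Delta v+t|A|^2v=0,
\]
in which the \emph{coupling} $t$ is allowed to vary. To remove the area bound, we carry an integrability estimate continuously from $t=0$, where $v$ is harmonic, to $t$ close to $1$, where $v$ is almost a Jacobi field. To reach $p=6$, we let $t$ be a function with values essentially in $[1,2]$. We then test the second variation with the solution of a logistic equation, instead of a power of $|A|$. Finally, for embedded hypersurfaces we cut this test function into many pieces, each of which contributes to the index.

Several ingredients come from earlier work:
\begin{itemize}
\item The combination of the Simons and Bochner formulas with the divergence of $A^2$ is taken from \cite{HLW26}, where the weight is a power of the Green function of the Laplacian (see also \cite{Col12}). So are the continuation in the exponent of the weight, and the idea of testing stability with the norm of a pair of functions. What we add is the variation of $t$, used together with a direction-dependent Kato inequality.
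\item The distance between nearby sheets is classically known to behave like a Jacobi field. We measure it by the inscribed radius, in the spirit of \cite{And12,Bre15}. A splitting into sheeted and non-sheeted regions was used to count unstable directions in \cite{Son23}.
\end{itemize}

\section{Main results}

We work with smooth six-dimensional manifolds $\Sigma$ without boundary, minimally immersed in a Riemannian $7$-manifold $M$. We use the following conventions:
\begin{itemize}
\item $A$ is the second fundamental form, $\nu$ is a local unit normal, and
\[
Q(u):=\int_\Sigma|\nabla u|^2-Vu^2,\qquad V:=|A|^2+\Ric_M(\nu,\nu).
\]
\item $\ind(\Sigma)$ is the index of the second variation of area on compactly supported normal vector fields. If $\Sigma$ is two-sided, this is the index of $Q$.
\item A \emph{minimal hypersurface in} an open set $D\subset M$ is embedded and relatively closed in $D$. No such assumption is made on a \emph{minimal immersion}.
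\end{itemize}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $\Sigma\to\R^7$ be a complete, connected, two-sided minimal immersion with finite Morse index. Then
\begin{equation}\label{eq:finite}
\int_\Sigma|A|^6<\infty.
\end{equation}
If $\Sigma$ is moreover properly embedded, then, for a universal constant $C$,
\begin{equation}\label{eq:comparable}
\frac1C\ind(\Sigma)\le\int_\Sigma|A|^6\le C\ind(\Sigma).
\end{equation}
\end{theorem}

\begin{remark}\label{rem:anderson}
By \cite{And84}, a complete connected minimal immersion satisfying \eqref{eq:finite} is proper, has finitely many ends, and has Euclidean area growth. Thus, for connected hypersurfaces, the area hypothesis in the structure theorem \cite[Theorem 2.4]{FFS26} can now be dropped in the whole range $3\le n\le7$.
\end{remark}

The analytic core of \eqref{eq:comparable} is the case $p=6$ of \eqref{eq:SSYp}.

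\begin{theorem}\label{thm:SSY}
Let $\Sigma\to\R^7$ be a two-sided stable minimal immersion, not necessarily complete. Then, for a universal constant $C$ and every compactly supported Lipschitz function $\chi\ge0$,
\[
\int_\Sigma|A|^6\chi^6\le C\int_\Sigma|\nabla\chi|^6.
\]
\end{theorem}

For embedded hypersurfaces we can drop stability, at a cost which is linear in the index. We allow for a curved ambient space.

\begin{definition}[Normalised manifolds]
A complete Riemannian $7$-manifold is \emph{normalised} if its injectivity radius is at least $10$ and $|\Rm|+|\nabla\Rm|\le\ep_0$. Here $\ep_0>0$ is a small universal constant, fixed in \eqref{eq:basic}.
\end{definition}

Euclidean space is normalised, and so is any closed manifold after a rescaling.

\begin{theorem}\label{thm:index}
Let $M$ be normalised, and let $\Sigma$ be a minimal hypersurface in $D\subset M$. Let $\chi:\Sigma\to[0,1]$ be Lipschitz, with compact support at distance more than $1$ from $M\setminus D$. Then, for a universal constant $C$,
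\[
\int_\Sigma|A|^6\chi^6\le C\ind(\Sigma)+C\int_\Sigma\big(\chi^6+|\nabla\chi|^6\big).
\]
\end{theorem}

\begin{corollary}\label{cor:closed}
Let $M$ be a closed Riemannian $7$-manifold. There is $C=C(M)$ such that every closed embedded minimal hypersurface $\Sigma\subset M$ satisfies
\[
\int_\Sigma|A|^6+\sum_{i=0}^6b_i(\Sigma)\le C\big(\ind(\Sigma)+\Area(\Sigma)\big),
\]
with Betti numbers taken over any field. If $\Ric_M>0$, then also
\[
\Area(\Sigma)+\int_\Sigma|A|^6+\sum_{i=0}^6b_i(\Sigma)\le C\big(1+\ind(\Sigma)\big).
\]
\end{corollary}

\begin{remark}
Buzano and Sharp \cite{BS18} bounded the total curvature by a non-explicit function of index and area. Song \cite{Son23} bounded the Betti numbers linearly in the index, with a constant depending on the area. The analogue of the first estimate in three-manifolds is due to Caniato \cite{Can26}. Since $\ind(\Sigma)\le C\int_\Sigma(1+|A|^6)$ by \cite{CT94}, our bounds on the total curvature have the optimal dependence on the index.
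\end{remark}

\begin{remark}
None of the three theorems extends to $\R^8$ with exponent $7$. Indeed, the area-minimising hypersurfaces of \cite{HS85} asymptotic to the Simons cone have Euclidean area growth and infinite total curvature. We do not know whether \eqref{eq:comparable} holds for immersions.
\end{remark}

Theorems~\ref{thm:SSY} and~\ref{thm:index} are proved in Sections~\ref{sec:SSY} and~\ref{sec:count}, and Theorem~\ref{thm:main} in Section~\ref{sec:finite}.

\section{The Schoen--Simon--Yau inequality in dimension seven}\label{sec:SSY}

\subsection{Preliminaries}
Let $\Sigma$ be minimally immersed in a normalised manifold, and put $F:=(1+|A|^2)^{1/2}$. Let $T$ be the orthogonal projection of $\nabla A$ onto the totally symmetric trace-free $3$-tensors. By the equations of Simons, Codazzi and Gauss, we can fix $\ep_0$ so that
\begin{equation}\label{eq:basic}
\begin{gathered}
\big|\tfrac12\Delta|A|^2-|\nabla A|^2+|A|^4\big|\le F^2,\qquad|\nabla A-T|\le1,\\
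|\Ric_\Sigma+A^2|\le1,\qquad|\Ric_M|\le1.
\end{gathered}
\end{equation}
In $\R^7$ all four left-hand sides vanish.

Given a smooth function $v>0$ on an open subset of $\Sigma$, we write
\[
\xi:=\nabla\log v,\quad N:=\nabla^2\log v,\quad X:=|A|^2,\quad Y:=|\xi|^2,\quad q:=-\frac{\Delta v}v=-\tr N-Y,
\]
and
\[
W:=|T|^2+|N|^2+X^2+Y^2.
\]

\begin{lemma}\label{lem:identity}
Let $\alpha,a,b,c,d\in\R$, let $r:=q+(1-\alpha)Y$, and set
\[
\Psi:=\tfrac a2\nabla X-bX\xi+cA^2\xi+dY\xi+N\xi-(\tr N)\xi.
\]
Then $v^{-\alpha}\dv(v^\alpha\Psi)=\cL+O(1+X+Y)$, with no error term in $\R^7$, where
\begin{align*}
\cL:={}&a(|T|^2-X^2)-(2b-a\alpha-c)\langle T,A\otimes\xi\rangle+(c\alpha-1)|A\xi|^2\\
&+|N|^2+\big\langle N,\,cA^2+(2d+\alpha)\,\xi\otimes\xi\big\rangle+r\,(bX-dY-q-Y).
\end{align*}
\end{lemma}

\begin{proof}
Write $\mathcal DZ:=\dv Z+\alpha Z\cdot\xi$ and $j:=\langle T,A\otimes\xi\rangle$, so that $\mathcal D\xi=-r$. Up to the errors in \eqref{eq:basic} we have $\dv(A^2)=\frac12\nabla X$, and
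\begin{equation}\label{eq:five}
\begin{gathered}
\mathcal D(\tfrac12\nabla X)=|T|^2-X^2+\alpha j,\qquad\mathcal D(X\xi)=2j-rX,\\
\mathcal D(A^2\xi)=\langle N,A^2\rangle+j+\alpha|A\xi|^2,\qquad\mathcal D(Y\xi)=2N(\xi,\xi)-rY,\\
\mathcal D\big(N\xi-(\tr N)\xi\big)=|N|^2+\alpha N(\xi,\xi)-|A\xi|^2-r(q+Y).
\end{gathered}
\end{equation}
The last line is Bochner's formula. The lemma is a linear combination of these identities.
\end{proof}

If $a>0$, then, with $C$ depending on the parameters,
\begin{equation}\label{eq:coercive}
\cL\ge\tfrac a2|T|^2+\tfrac12|N|^2-C(X^2+Y^2+q^2),\qquad|\Psi|\le C(1+W)^{3/4}.
\end{equation}
In $\R^7$ one has $|\Psi|\le CW^{3/4}$.

We next reduce lower bounds for $\cL$ to scalar inequalities. For use in Section~\ref{sec:finite}, we include a term which will come from stability. Given $s_1,s_2\ge0$ and a vector $w$, let
\[
\cS:=(s_1X+s_2Y)\big(X+|w|^2-\alpha\,w\cdot\xi\big)-2s_1\langle T,A\otimes w\rangle-2s_2N(\xi,w).
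\]
Given also $t,\sigma,\omega\in\R$, put $\mu:=2b-a\alpha-c+2s_1\omega$ and $\eta:=2d+\alpha-2s_2\omega$. Define $P:=P_2X^2+P_1XY+P_0Y^2$ by
\begin{equation}\label{eq:P}
\begin{aligned}
P_2:={}&s_1-a+\big(b-\tfrac c6\big)t-\tfrac56t^2-\tfrac2{15}c^2,\\
P_1:={}&-\big(\tfrac13+\tfrac\sigma2\big)\frac{\mu^2}{4a}+\sigma\big(c\alpha-1-\tfrac12c\eta\big)+\tfrac1{12}(c-2t)(\eta-2)\\
&+(1-\alpha)(b-t)-t(1+d)+s_2+s_1(\omega^2-\alpha\omega),\\
P_0:={}&\tfrac16(1-\eta)-\tfrac5{24}\eta^2-(1-\alpha)(1+d)+s_2(\omega^2-\alpha\omega).
\end{aligned}
\end{equation}
The next lemma is purely algebraic. It holds for all $A,T,N,\xi,w$ on $\R^6$ with the symmetries above, with $q:=-\tr N-Y$.

\begin{lemma}\label{lem:algebra}
Let $a>0$ and $\kappa_1,\kappa_2\in\R$. Assume that $P\ge\kappa_1X^2+\kappa_2Y^2$ for all $X,Y\ge0$, $\omega\in\R$ and $\sigma\in\{0,\frac56\}$. Then
\[
\cL+\cS\ge\kappa_1X^2+\kappa_2Y^2\qquad\text{whenever}\quad q=tX.
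\]
\end{lemma}

\begin{proof}
Denote trace-free parts by $(\cdot)^\circ$. Since $\tr A=0$, the eigenvalues of $A^2$ lie in $[0,\frac56X]$ and $\tr A^4\le\frac7{10}X^2$ (see e.g.\ \cite[Section 3.1]{HLW26}). Hence $|(A^2)^\circ|^2\le\frac8{15}X^2$.

For a vector $z$, the symmetrisation of $A\otimes z$ has squared norm $\frac13(X|z|^2+2|Az|^2)$ and trace $\frac23Az$. Removing the trace lowers the squared norm by $\frac38|\frac23Az|^2$. This gives the Kato-type inequality
\begin{equation}\label{eq:kato}
\langle T,A\otimes z\rangle^2\le|T|^2\big(\tfrac13X|z|^2+\tfrac12|Az|^2\big).
\end{equation}

Set $\bar\mu:=(2b-a\alpha-c)\xi+2s_1w$ and $\bar\eta:=(2d+\alpha)\xi-2s_2w$. By \eqref{eq:kato}, the terms of $\cL+\cS$ containing $T$ satisfy
\[
a|T|^2-\langle T,A\otimes\bar\mu\rangle\ge-\tfrac1{4a}\big(\tfrac13X|\bar\mu|^2+\tfrac12|A\bar\mu|^2\big).
\]
With $B:=cA^2+\frac12(\xi\otimes\bar\eta+\bar\eta\otimes\xi)$, the terms containing $N$ satisfy
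\[
|N|^2+\langle N,B\rangle\ge\tfrac16(q+Y)(q+Y-cX-\xi\cdot\bar\eta)-\tfrac14|B^\circ|^2,
\]
and
\[
|B^\circ|^2\le\tfrac8{15}c^2X^2+2c\big(A\xi\cdot A\bar\eta-\tfrac16X\,\xi\cdot\bar\eta\big)+\tfrac56Y|\bar\eta|^2.
\]
Diagonalise $A$, and denote the eigenvalues of $A^2$ by $\sigma_iX$, with $\sigma_i\in[0,\frac56]$. By continuity we may assume that all components $\xi_i$ are nonzero. Inserting the three bounds above and $q=tX$, we obtain
\[
\cL+\cS\ge\sum_{i=1}^6\frac{\xi_i^2}Y\,P\big|_{\sigma=\sigma_i,\ \omega=w_i/\xi_i}.
\]
Since $P$ is affine in $\sigma$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:SSY}}
The first consequence is a Caccioppoli inequality which is linear in $v$. It does not use stability.

\begin{lemma}\label{lem:cacc}
Let $\chi\ge0$ be Lipschitz with compact support, let $v>0$ be smooth near $\supp\chi$, and let $e:=\dist(q,[X,2X])$. Then
\[
\int\chi^6v\,(1+W)\le C\int v\big(\chi^2|\nabla\chi|^4+\chi^6(1+e^2)\big).
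\]
\end{lemma}

\begin{proof}
Take $\alpha=1$, $s_1=s_2=0$ and $(a,b,c,d)=(\frac{27}{16},\frac{91}{32},1,-\frac76)$. Then $\mu=3$, $\eta=-\frac43$, and
\[
P_1=\tfrac{13}{18}(t-1),\qquad P_0=\tfrac1{54}.
\]
The coefficient $P_2$ is concave in $t$, and equals $\frac{11}{480}$ at $t=1$ and $\frac15$ at $t=2$. By Lemma~\ref{lem:algebra}, $\cL\ge\frac1{54}(X^2+Y^2)$ whenever $q\in[X,2X]$. A convex combination with \eqref{eq:coercive} improves this to $\cL\ge c_0W$ for some $c_0>0$.

In general, we can bring $q$ into $[X,2X]$ by adding $\pm\frac e6\mathrm{Id}$ to $N$. This changes $\cL$ and $W$ by at most $C(eW^{1/2}+e^2)$. Lemma~\ref{lem:identity} then gives
\[
v^{-1}\dv(v\Psi)\ge\tfrac{c_0}2(1+W)-C(1+e^2).
\]
Multiply by $\chi^6v$ and integrate by parts. By \eqref{eq:coercive},
\[
\chi^5|\nabla\chi||\Psi|\le C\big(\chi^6(1+W)\big)^{3/4}\big(\chi^2|\nabla\chi|^4\big)^{1/4},
\]
and Young's inequality concludes the proof.
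\end{proof}

We can now construct the test function.

\begin{lemma}\label{lem:test}
Let $\chi\ge0$ be Lipschitz with compact support. There is a smooth function $v\ge F^2$, defined near $\supp\chi$, such that
\[
u:=\chi^3v,\qquad S:=\int\chi^6v^3,\qquad R:=\int\big(\chi^6+|\nabla\chi|^6\big)
\]
satisfy, for universal constants $c_1,C>0$,
\begin{gather}
Q(u)\le-c_1S+CR,\label{eq:negative}\\
\int|\nabla u|^2+\int\chi^6\big(|\nabla v|^2+v|\nabla A|^2\big)\le C(S+R).\label{eq:energy}
\end{gather}
\end{lemma}

\begin{proof}
Let $\beta\in(0,1)$ be a small constant, to be fixed. On a compact smooth domain containing $\supp\chi$ in its interior, consider the equation
\begin{equation}\label{eq:logistic}
-\Delta v=F^2v+(1+\beta)F^4-\beta v^2,
\end{equation}
with $v=F^2$ on the boundary, if there is one. By \eqref{eq:basic} we have $-\Delta F^2\le2|A|^4+2F^2\le2F^4$, so $F^2$ is a subsolution. Large constants are supersolutions. Hence there is a smooth solution $v\ge F^2$. For this solution,
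\[
q=\big(F^2+F^4/v\big)+\beta\big(F^4/v-v\big).
\]
The first term lies in $[X+1,2X+2]$ and the second in $[-\beta v,0]$, so $e\le2+\beta v$. Lemma~\ref{lem:cacc} and Young's inequality give
\begin{equation}\label{eq:small}
\int\chi^6v\,(1+W)\le C_1\beta^2S+C_\beta R,
\end{equation}
with $C_1$ independent of $\beta$. On the other hand, testing \eqref{eq:logistic} with $\chi^6v$ gives
\begin{equation}\label{eq:tested}
\int|\nabla u|^2-F^2u^2=-\beta S+(1+\beta)\int\chi^6vF^4+9\int\chi^4v^2|\nabla\chi|^2.
\end{equation}
Since $V\ge F^2-2$ and $F^4\le2(1+W)$, we obtain
\[
Q(u)\le\big(-\beta+4C_1\beta^2+\tfrac14\beta\big)S+C_\beta R.
\]
Fixing $\beta$ with $16C_1\beta\le1$ proves \eqref{eq:negative}. Finally, \eqref{eq:energy} follows from \eqref{eq:small} and \eqref{eq:tested}, because $F^2u^2\le\chi^6v^3$, $|\nabla v|^2=v^2Y\le v^3+vW$ and $|\nabla A|^2\le1+W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SSY}]
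Stability and \eqref{eq:negative} give $\int|A|^6\chi^6\le S\le CR$. We apply this to the rescaled immersion $\ep\Sigma$. The term $\int\chi^6$ is multiplied by $\ep^6$, and the other two terms are unchanged. It remains to let $\ep\to0$.
\end{proof}

\section{Counting unstable directions}\label{sec:count}

\subsection{Preliminaries}
In this section $\Sigma$ is a minimal hypersurface in $D\subset M$, with $M$ normalised. Let $\Sigma'$ be the set of points of $\Sigma$ at distance more than $1$ from $M\setminus D$, and let $\widetilde\Sigma$ be its double cover by unit normals. For $x\in\widetilde\Sigma$ with normal $\nu$, let $\gamma_x(s):=\exp_x(s\nu)$. We define the \emph{gap}
\[
h(x):=\max\big\{s\in[0,\tfrac14]:\dist(\gamma_x(s),\Sigma)=s\big\}.
\]
We use three standard facts about the cut locus (see e.g.\ \cite{IT01}). The function $h$ is positive and continuous. The map $(x,s)\mapsto\gamma_x(s)$ is injective on $\{0<s<h(x)\}$. If $h(x)<\frac14$ and $\gamma_x(h(x))$ is not a focal point along $\gamma_x$, then $\gamma_x(h(x))=\gamma_y(h(x))$ for another unit normal $y\ne x$ of $\Sigma$.

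Let $J(s)$ be the differential of $x\mapsto\gamma_x(s)$, viewed as an endomorphism of $T_x\Sigma$ by parallel transport. It solves $J''+R_sJ=0$ with $J(0)=\mathrm{Id}$ and $J'(0)=-A$, where $R_s=\Rm(\cdot,\gamma_x')\gamma_x'$. We have $|R_s|+|\partial_sR_s|\le C$, and the derivative along $\Sigma$ satisfies $|\nabla R_s|\le CF$. Thus there is a small universal $\delta_0>0$ such that, for $0\le sF\le\delta_0$,
\begin{equation}\label{eq:jacobi}
\begin{gathered}
J=\mathrm{Id}-sA+O(s^2),\qquad J'=-A-sR_0+O(s^2F),\\
|\nabla J|\le Cs(|\nabla A|+1),\qquad\det J\ge\tfrac12.
\end{gathered}
\end{equation}
In particular, if $h\ge\tau$ and $\tau F\le\delta_0$ on a set $E\subset\widetilde\Sigma$, then
\begin{equation}\label{eq:packing}
\Area(E)\le\frac2\tau\Vol\big(\{\dist(\cdot,E)\le\tau\}\big).
\end{equation}

So the area is controlled where the gap is not small. Where it is small, the gap is almost a supersolution of the Jacobi equation:

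\begin{lemma}\label{lem:gap}
The function $h$ is locally semiconcave in $U:=\{hF<\delta_0\}$. Let $\zeta:=\nabla\log h$. For every Lipschitz $\varphi\ge0$ with compact support in $U$,
\begin{equation}\label{eq:gap}
\int\varphi(V+|\zeta|^2)-\nabla\varphi\cdot\zeta\le C\int hF\big(|\nabla\varphi||\zeta|+\varphi F^2+\varphi|\zeta|^2\big)+C\int\varphi h|\nabla A||\zeta|.
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in U$, $\tau:=h(x)$ and $p:=\gamma_x(\tau)$. By \eqref{eq:jacobi}, $p$ is not a focal point, so $p=\gamma_y(\tau)$ for some $y\neq x$. Put $e_1:=\gamma_x'(\tau)$, $e_2:=\gamma_y'(\tau)$ and $\theta:=e_1\cdot e_2<1$.

\smallskip
\noindent{\bf Step 1.} Semiconcavity.

The quantity $1-\theta$ is locally bounded below in $U$. Indeed, if $x_k\to x$ and $\theta_k\to1$, then $y_k\to x$ too. This contradicts the injectivity of the normal exponential map near $(x,h(x))$.

The function $(x',s)\mapsto s-\dist(\gamma_{x'}(s),y)$ vanishes at $(x,\tau)$, where its $s$-derivative is $1-\theta$. Its zero set nearby is therefore the graph of a smooth function of $x'$. The size of the neighbourhood and the $C^2$ norm of this graph are locally uniform in $x$. Since $s-\dist(\gamma_{x'}(s),y)\le0$ for all $s\le h(x')$, the graph touches $h$ from above at $x$. Hence $h$ is locally semiconcave.

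\smallskip
\noindent{\bf Step 2.} Variation of the two segments.

Assume that $h$ has a second-order Taylor expansion at $x$, which holds almost everywhere. Let $x(r)$ and $y(r)$ be geodesics of $\Sigma$ starting at $x$ and $y$, with velocities $z$ and $w$. Let $p(r):=\gamma_{x(r)}(h(x(r)))$, and denote by dots the derivatives at $r=0$. Then $\dot p=Jz+\dot he_1$, and
\[
h(x(r))\le\dist(p(r),y(r)),\qquad\text{with equality at }r=0.
\]
To first order this gives $\dot h=\dot p\cdot e_2$, that is, $(1-\theta)\dot h=Jz\cdot e_2$. Consequently,
\begin{equation}\label{eq:G}
G:=\sqrt{\frac{1+\theta}{1-\theta}}\le2|\nabla h|=2\tau|\zeta|.
\end{equation}
Moreover, the component of $\dot p$ orthogonal to $e_2$ is $Jz+\dot h(e_1-e_2)=\mathcal RJz$, where $\mathcal R$ is the reflection which exchanges $e_1$ and $e_2$.

To second order, the second variation of length along $\gamma_y$ gives
\begin{equation}\label{eq:second}
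\ddot h\le\ddot p\cdot e_2-A_y(w,w)+\frac{|\mathcal RJz-w|^2}\tau-\int_0^\tau\langle\Rm(Z,\gamma_y')\gamma_y',Z\rangle\,ds.
\end{equation}
Here vectors are identified by parallel transport, and $Z$ interpolates linearly between $w$ and $\mathcal RJz$. In Fermi coordinates over a neighbourhood of $x$, the metric is $ds^2+J^{\mathsf T}J$. Its Christoffel symbols give
\[
\ddot p\cdot e_1=\ddot h-J'z\cdot Jz,\qquad|\ddot p-(\ddot p\cdot e_1)e_1|\le C\big(|\nabla J|+|J'||\nabla h|\big)|z|^2.
\]

\smallskip
\noindent{\bf Step 3.} Choice of directions.

Let $E_i$ be orthonormal principal directions at $x$, with curvatures $k_i$. We choose
\[
z_i:=(1+2\tau k_i)E_i,\qquad w_i:=\mathcal RE_i.
\]
The $w_i$ form an orthonormal basis of $T_y\Sigma$, so $\sum_iA_y(w_i,w_i)=0$. By \eqref{eq:jacobi} we have $Jz_i=(1+\tau k_i)E_i+O(\tau^2F^2)$. Using $\sum_ik_i=0$, we find
\begin{gather*}
\sum_i\frac{|\mathcal RJz_i-w_i|^2}\tau=\tau|A|^2+O(\tau^2F^3),\\
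\sum_iJ'z_i\cdot Jz_i=-3\tau|A|^2-\tau\Ric_M(\nu,\nu)+O(\tau^2F^3).
\end{gather*}
The curvature integrals in \eqref{eq:second} add up to $\tau\Ric_M(\nu,\nu)+O(\tau^2F+\tau|e_1+e_2|)$. Set $\mathbf a:=(\mathrm{Id}+2hA)^2$, and sum \eqref{eq:second} over $i$. Since $1+3\theta=2(1+\theta)-(1-\theta)$, we obtain
\begin{align*}
(1-\theta)\langle\mathbf a,\nabla^2h\rangle\le{}&-(1-\theta)\tau V+2(1+\theta)\tau|A|^2+C\tau^2F^3+C\tau|e_1+e_2|\\
&+C\tau\sqrt{1-\theta^2}\,\big(|\nabla A|+1+F|\zeta|\big).
\end{align*}
We divide by $(1-\theta)\tau$, and note that
\[
\frac2{1-\theta}=1+G^2,\qquad\frac{|e_1+e_2|}{1-\theta}=G\sqrt{1+G^2},\qquad\frac{\sqrt{1-\theta^2}}{1-\theta}=G.
\]
Together with \eqref{eq:G} and $hF\le1$, this yields
\begin{equation}\label{eq:pointwise}
\frac{\langle\mathbf a,\nabla^2h\rangle}h\le-V+ChF(F^2+|\zeta|^2)+Ch|\nabla A||\zeta|\qquad\text{a.e. in }U.
\end{equation}

\smallskip
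\noindent{\bf Step 4.} Integration by parts.

By semiconcavity, the singular part of the distributional Hessian of $h$ is nonpositive. Therefore
\[
\int\frac\varphi h\langle\mathbf a,\nabla^2h\rangle\ge\int\varphi\,\mathbf a(\zeta,\zeta)-\mathbf a(\nabla\varphi,\zeta)-\varphi\,(\dv\mathbf a)\cdot\zeta.
\]
Since $|\mathbf a-\mathrm{Id}|\le ChF$ and $|\nabla\mathbf a|\le Ch(F|\zeta|+|\nabla A|)$, \eqref{eq:gap} follows from \eqref{eq:pointwise}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:index}}
The next lemma says that, up to a small error, each unit of index accounts for a bounded amount of negative second variation.

\begin{lemma}\label{lem:count}
For every $\kappa>0$ there is $K=K(\kappa)\geq1$ with the following property. Let $u$ be Lipschitz with compact support in $\Sigma'$, and let $\lambda$ be smooth near $\supp u$. Assume that $\lambda\ge F$ and $0\le u\le\lambda^2$, and set
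\[
\cE:=\int|\nabla u|^2+u^2\Big(\lambda^2+\frac{|\nabla\lambda|^2+|\nabla A|^2}{\lambda^2}\Big),\qquad E_K:=\{h\ge1/K,\ F\le K\}\subset\widetilde\Sigma.
\]
Then
\[
Q(u)\ge-\kappa\,\cE-K\ind(\Sigma)-K\int_{E_K}u^2.
\]
\end{lemma}

\begin{proof}
We lift $u$ and $\lambda$ to $\widetilde\Sigma$, which doubles $Q(u)$ and $\cE$. Put $z:=\log(h\lambda)$. We will use repeatedly that $Q(u)=\sum_iQ(u\rho_i)-\int u^2\sum_i|\nabla\rho_i|^2$ whenever $\sum_i\rho_i^2=1$.

\smallskip
\noindent{\bf Step 1.} The gradient of the gap.

If $\varphi$ is supported in $\{h\lambda\le\delta\}$, with $\delta<\delta_0$, then \eqref{eq:gap} implies
\begin{equation}\label{eq:gap2}
\int\varphi(V+|\zeta|^2)-\nabla\varphi\cdot\zeta\le C\delta\int|\nabla\varphi||\zeta|+\varphi\big(|\zeta|^2+\lambda^2+\lambda^{-2}|\nabla A|^2\big).
\end{equation}
Take $\varphi=u^2\Theta(z)$ with $\Theta(z):=\min\{1,(\log\delta-z)_+\}$. Since $\Theta'\le0$,
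\[
-\nabla\varphi\cdot\zeta\ge u^2|\Theta'|\big(|\zeta|^2-|\zeta||\nabla\log\lambda|\big)-2u\Theta|\nabla u||\zeta|.
\]
Also $V\ge-1$. For a small universal $\delta=\delta_1$, we can absorb the error terms containing $\zeta$ and get $\int u^2(\Theta+|\Theta'|)|\zeta|^2\le C\cE$. Hence
\begin{equation}\label{eq:hardy}
\int_{\{h\lambda<\delta_1\}}u^2\big(|\zeta|^2+|\nabla z|^2\big)\le C\cE.
\end{equation}

\smallskip
\noindent{\bf Step 2.} The thin part.

Let $L$ be large, with $e^{-L}<\delta_1$. Let $\vartheta(z)$ equal $0$ for $z\le-2L$, equal $\frac\pi2$ for $z\ge-L$, and be affine in between. Set $u':=u\cos\vartheta(z)$ and $u'':=u\sin\vartheta(z)$. Both are Lipschitz by Lemma~\ref{lem:gap}.

For $\varphi=(u')^2$, the left-hand side of \eqref{eq:gap2} equals $\int|\nabla u'-u'\zeta|^2-Q(u')$. Taking $\delta=e^{-L}$ and using \eqref{eq:hardy}, we get $Q(u')\ge-Ce^{-L}\cE$. By \eqref{eq:hardy} again,
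\begin{equation}\label{eq:thin}
Q(u)\ge Q(u'')-CL^{-2}\cE.
\end{equation}

\smallskip
\noindent{\bf Step 3.} Decomposition of the thick part.

Choose Lipschitz functions $\omega_j$, $j\ge0$, supported in $[(j-1)L,(j+1)L]$, such that $\sum_j\omega_j^2=1$ and $\sum_j|\omega_j'|^2\le CL^{-2}$ on $[0,\infty)$. For $j\ge2$ put $r_j:=Le^{-(j-1)L}$, which is less than $\frac14$ for $L$ large. Choose functions $\rho_{jk}$ on $M$ with $\sum_k\rho_{jk}^2=1$ and $\sum_k|\nabla\rho_{jk}|^2\le Cr_j^{-2}$, supported in balls $B_{jk}$ of radius $r_j$. For fixed $j$, we may assume that each ball meets at most $C$ others. Set
\[
u_j:=u''\omega_j(\log\lambda),\qquad u_{jk}:=u_j\rho_{jk}.
\]
On $\supp u_j$ we have $r_j^{-1}\le\lambda/L$, and so
\begin{equation}\label{eq:IMS}
Q(u'')\ge Q(u_0)+Q(u_1)+\sum_{j\ge2}\sum_kQ(u_{jk})-CL^{-2}\cE.
\end{equation}
On $\supp u_j$ we also have
\[
\lambda\le\Lambda_j:=e^{(j+1)L},\qquad h\ge\tau_j:=e^{-2L}/\Lambda_j,\qquad V\le\Lambda_j^2.
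\]
In particular, $Q(u_0)+Q(u_1)\ge-K\int_{E_K}u^2$ if $K\ge e^{4L}$. For $j\ge2$, \eqref{eq:packing} gives $\Area(\supp u_{jk})\le Cr_j^7/\tau_j$. Since $u\le\lambda^2$,
\begin{equation}\label{eq:piece}
Q(u_{jk})\ge-C\Lambda_j^6r_j^7/\tau_j=-CL^7e^{16L}.
\end{equation}
This bound does not depend on $j$ or $k$.

\smallskip
\noindent{\bf Step 4.} Counting.

If $u_{jk}\not\equiv0$, the doubled ball $2B_{jk}$ is contained in $D$. As it is simply connected, $\Sigma$ is two-sided there, and $u_{jk}$ consists of two functions on $\Sigma\cap2B_{jk}$. If $Q(u_{jk})<0$, one of them defines a normal field with negative second variation, supported in
\[
B_{jk}\cap\{|\log\lambda-jL|\le L\}.
\]
These sets can be divided into a universally bounded number of families, each consisting of disjoint sets. Hence $Q(u_{jk})<0$ for at most $C\ind(\Sigma)$ pairs $(j,k)$. The lemma follows from \eqref{eq:thin}, \eqref{eq:IMS} and \eqref{eq:piece}, taking $L$ large in terms of $\kappa$.
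\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Let $v,u,S,R$ be as in Lemma~\ref{lem:test}, and let $\lambda:=\sqrt v$. Then $\lambda\ge F$ and $u\le\lambda^2$, and \eqref{eq:energy} gives $\cE\le C(S+R)$. By \eqref{eq:negative} and Lemma~\ref{lem:count},
\[
c_1S\le CR+C\kappa(S+R)+K\ind(\Sigma)+2K\int\chi^6v^2.
\]
We fix $\kappa$ small, and note that $\int\chi^6v^2\le S^{2/3}R^{1/3}$. It follows that $S\le C(\ind(\Sigma)+R)$. Since $v^3\ge|A|^6$, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Rescale $M$ so that it is normalised. Theorem~\ref{thm:index} with $\chi=1$ gives
\[
\int F^6\le C(\ind(\Sigma)+\Area(\Sigma)).
\]
Embed $M$ isometrically in a Euclidean space. The second fundamental form of $\Sigma$ in this space is at most $CF$, so the Chern--Lashof inequality \cite{CL58} gives $\sum_ib_i(\Sigma)\le C\int F^6$. This proves the first estimate.

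Assume now that $\Ric_M\ge\rho>0$. We apply Lemma~\ref{lem:count} with $u=1$ and $\lambda=F$. Integrating the first bound in \eqref{eq:basic} gives $\int|\nabla A|^2\le2\int F^6$, so $\cE\le C\int F^6$. By \eqref{eq:packing}, $\Area(E_K)\le CK\Vol(M)$. Thus
\[
\rho\Area(\Sigma)\le-Q(1)\le C\kappa\big(\ind(\Sigma)+\Area(\Sigma)\big)+K\ind(\Sigma)+CK^2\Vol(M).
\]
For $\kappa$ small this gives $\Area(\Sigma)\le C(1+\ind(\Sigma))$, and the second estimate follows.
\end{proof}

\section{Minimal hypersurfaces with finite Morse index}\label{sec:finite}

\subsection{Preliminaries}
Let $\Sigma\to\R^7$ be as in Theorem~\ref{thm:main}. In this section constants may depend on $\Sigma$, unless they are called universal. Since the index is finite, $\Sigma$ is stable outside a nonempty compact smooth domain $\mathcal K$ \cite{FC85}.

By \cite[Corollary 1.3]{HLW26}, a two-sided stable minimal immersion in $\R^7$ satisfies $|A|\le C/\mathrm d$, where $\mathrm d$ is the intrinsic distance to its boundary. Hence $|A|$ is bounded on $\Sigma$ (see also Remark~\ref{rem:bernstein}). In particular, $\Sigma$ has bounded geometry.

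\begin{lemma}\label{lem:vt}
For each $t\in[0,1)$ there is a positive solution $v_t$ of
\[
\Delta v_t+t|A|^2v_t=0\quad\text{in }\Sigma\setminus\mathcal K,\qquad v_t=1\quad\text{on }\partial\mathcal K,
\]
such that $v_t\to0$ at infinity, $\int|\nabla v_t|^2<\infty$, and $|\nabla\log v_t|$ is bounded. Moreover,
\begin{equation}\label{eq:logconvex}
v_{(1-\theta)t+\theta t'}\le v_t^{1-\theta}v_{t'}^\theta\qquad\text{for all }t,t'\in[0,1),\ \theta\in[0,1].
\end{equation}
\end{lemma}

\begin{proof}
Outside $\mathcal K$, stability gives $\int|\nabla\varphi|^2-t|A|^2\varphi^2\ge(1-t)\int|\nabla\varphi|^2$. So the maximum principle holds on bounded domains, and we can solve the problem on an exhaustion, with zero data on the outer boundary. The solutions are nonnegative and increase with the domain. By the Michael--Simon inequality $\|\varphi\|_{L^3}\le C\|\nabla\varphi\|_{L^2}$ \cite{MS73}, their Dirichlet energies and $L^3$ norms stay bounded. Let $v_t$ be the limit. The Harnack inequality and elliptic estimates give the bound on $|\nabla\log v_t|$, and then $v_t\in L^3$ gives the decay.

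Finally, $\Delta\log v_t+|\nabla\log v_t|^2=-t|A|^2$. By convexity of $|\cdot|^2$, the right-hand side of \eqref{eq:logconvex} is a positive supersolution for the coupling $(1-\theta)t+\theta t'$. It therefore lies above all the approximating solutions.
\end{proof}

We use the notation of Section~\ref{sec:SSY} with $v=v_t$, and integrate over $\Sigma\setminus\mathcal K$. Our cutoffs have the form
\[
\chi=\phi(-\log v),\qquad\phi:\R\to[0,1]\ \text{Lipschitz, with compact support in }(1,\infty).
\]
They have compact support in $\Sigma\setminus\mathcal K$, and $|\nabla\chi|^2=|\phi'|^2Y$.

\begin{lemma}\label{lem:three}
There are $\alpha_0\in(\frac12,\frac23)$, $\alpha_1>1$, $t_1\in(0,1)$ and $C$ such that the following hold for all such cutoffs.
\begin{enumerate}
\item[(i)] If $t=0$ and $\alpha\in[\alpha_0,\alpha_1]$, or if $t\in[0,1)$ and $\alpha\in[\alpha_0,\frac23]$, then
\[
\int v^\alpha\chi^4(X^2+Y^2)\le C\int v^\alpha|\phi'|^4Y^2.
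\]
\item[(ii)] If $t\in[0,1)$ and $\alpha\in[\frac23,2]$, then
\[
\int v^\alpha\chi^4Y^2\le C\int v^\alpha|\phi'|^4Y^2+C\int v^\alpha\chi^4X^2.
\]
\item[(iii)] If $t=t_1$ and $\alpha\in[0,\alpha_0]$, then
\[
\int v^\alpha\chi^4(X^2+XY)\le C\int v^\alpha|\phi'|^4XY.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent{\bf Step 1.} Choice of parameters for (i).

We use one set of parameters on each of three segments in the $(t,\alpha)$-plane. All decimals in this table are exact.
\[
\begin{array}{c|c|cccccc}
&\text{endpoints }(t,\alpha)&a&b&c&d&s_1&s_2\\\hline
\mathrm I&(0,1),\ (0,2/3)&0.8&0.4&0.9&-0.6&1&0.25\\
\mathrm{II}&(0,2/3),\ (3/5,2/3)&1.25&0.9&1.15&-0.65&1.45&0.25\\
\mathrm{III}&(3/5,2/3),\ (1,2/3)&1.5&1.45&1.45&-0.85&1.5&0.1
\end{array}
\]
We claim that along each segment, for some $c_0>0$,
\begin{equation}\label{eq:Ppos}
P\ge c_0(X^2+Y^2)\qquad\text{for all }X,Y\ge0,\ \omega\in\R,\ \sigma\in\{0,\tfrac56\}.
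\end{equation}
By \eqref{eq:P}, $P$ is concave in $t$ and concave in $\alpha$, so it suffices to consider the endpoints. Write $P_1=m_0+m_1\omega+m_2\omega^2$ and $P_0=n_0+n_1\omega+n_2\omega^2$. In all cases,
\[
m_2\ge s_1\big(1-\tfrac{3s_1}{4a}\big)>0,\qquad n_2=s_2\big(1-\tfrac56s_2\big)>0.
\]
For $Y=1$ we have $\min_\omega P=p(X)/(m_2X+n_2)$, where $p$ is the cubic
\[
p(X):=(m_2X+n_2)(P_2X^2+m_0X+n_0)-\tfrac14(m_1X+n_1)^2.
\]
The next table lists the coefficients of $X^3,X^2,X,1$ in $1000\,p$, each rounded down to an integer.
\[
\begin{array}{c|c|c|c}
&(t,\alpha)&\sigma=0&\sigma=5/6\\\hline
\mathrm I&(0,1)&53,\ -92,\ 42,\ 27&5,\ 11,\ -12,\ 27\\
\mathrm I&(0,2/3)&53,\ 58,\ 23,\ 3&5,\ 14,\ 4,\ 3\\
\mathrm{II}&(0,2/3)&21,\ 44,\ 20,\ 2&4,\ -15,\ 26,\ 2\\
\mathrm{II}&(3/5,2/3)&132,\ -38,\ -3,\ 2&28,\ -3,\ 3,\ 2\\
\mathrm{III}&(3/5,2/3)&144,\ -101,\ 17,\ 2&54,\ -59,\ 25,\ 2\\
\mathrm{III}&(1,2/3)&94,\ -89,\ 19,\ 2&35,\ -52,\ 27,\ 2
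\end{array}
\]
All twelve cubics are positive for $X\ge0$. The last three in the column $\sigma=0$ are
\begin{gather*}
2(1-5X)^2+X(132X^2-88X+17),\qquad2(1-2X)^2+X(144X^2-109X+25),\\
2(1-2X)^2+X(94X^2-97X+27),
\end{gather*}
and the quadratics multiplying $X$ have negative discriminant. Each of the other nine has at most one negative coefficient, and this coefficient forms with its two neighbours a quadratic of negative discriminant. This proves \eqref{eq:Ppos}.

These conditions are open in $\alpha$. Hence \eqref{eq:Ppos} holds on the whole range of (i), if $\alpha_0<\frac23$ and $\alpha_1>1$ are close enough to $\frac23$ and $1$.

\smallskip
\noindent{\bf Step 2.} Proof of (i).

Let $\Phi:=(s_1X+s_2Y)^{1/2}$ and $\psi:=v^{\alpha/2}\Phi$, which are locally Lipschitz. Let $w:=\nabla\log\psi$ where $\psi>0$, and $w:=0$ elsewhere. Since
\[
\Phi^2|w|^2=s_1\langle T,A\otimes w\rangle+s_2N(\xi,w)+\tfrac\alpha2\Phi^2\,w\cdot\xi,
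\]
we have $v^\alpha\cS=|A|^2\psi^2-|\nabla\psi|^2$ almost everywhere. Moreover, $\psi\le Cv^{\alpha/2}W^{1/4}$ and $|\nabla\psi|\le Cv^{\alpha/2}W^{1/2}$. The stability inequality $Q(\chi^2\psi)\ge0$ therefore gives
\[
\int v^\alpha\chi^4\cS\le CI,\qquad I:=\int v^\alpha\big(\chi^3|\nabla\chi|W^{3/4}+\chi^2|\nabla\chi|^2W^{1/2}\big).
\]
By Lemma~\ref{lem:identity} and an integration by parts, also $\int v^\alpha\chi^4\cL\le CI$. On the other hand, Lemma~\ref{lem:algebra}, \eqref{eq:Ppos} and \eqref{eq:coercive} give $(\cL+\cS)+\ep\cL\ge c_0'W$ for small $\ep,c_0'>0$. Hence $\int v^\alpha\chi^4W\le CI$, and Young's inequality gives $\int v^\alpha\chi^4W\le C\int v^\alpha|\nabla\chi|^4$. This proves (i).

\smallskip
\noindent{\bf Step 3.} Proof of (ii).

Take $a=1$, $b=c=s_1=s_2=0$ and $d=(\alpha-8)/10$. Then $P_0=(3-\alpha)(2\alpha-1)/10\ge\frac7{90}$, while $P_1$ and $P_2$ are bounded. Lemma~\ref{lem:algebra} and \eqref{eq:coercive} give $\cL\ge c_0'W-CX^2$, and we integrate as in Step 2.

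\smallskip
\noindent{\bf Step 4.} Proof of (iii).

The first two identities in \eqref{eq:five} give
\[
\mathcal D\big(\tfrac12\nabla X-bX\xi\big)=|T|^2-(2b-\alpha)j+(bt-1)X^2+b(1-\alpha)XY.
\]
By \eqref{eq:kato}, $j^2\le\frac34|T|^2XY$. So the right-hand side is at least $c_0'(|T|^2+X^2+XY)$, provided that
\[
bt>1\qquad\text{and}\qquad b(1-\alpha)-\tfrac3{16}(2b-\alpha)^2>0.
\]
For $b=1$ the last expression equals $\frac1{16}(2-3\alpha)(2+\alpha)$, which is positive on $[0,\alpha_0]$. We fix $b>1$ so that it stays positive there, and then fix $t_1\in(1/b,1)$. Multiplying by $v^\alpha\chi^4$ and integrating by parts leaves an error of at most
\[
C\int v^\alpha\chi^3|\phi'|\big(|T|\sqrt{XY}+XY\big).
\]
Young's inequality gives (iii).
\end{proof}

Inequalities of this type allow one to lower the exponent of the weight (compare \cite[Section 2.2]{HLW26}):

\begin{lemma}\label{lem:continuation}
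Let $v=v_t$, let $g\ge0$ be continuous on $\overline{\Sigma\setminus\mathcal K}$, and let $\alpha'<\alpha''$. Assume that
\[
\int v^\alpha\chi^4g\le C\int v^\alpha|\phi'|^4g+C
\]
for all $\alpha\in[\alpha',\alpha'']$ and all cutoffs as above. If $\int v^{\alpha''}g<\infty$, then $\int v^{\alpha'}g<\infty$.
\end{lemma}

\begin{proof}
Fix $\ep>0$ with $C\ep^4\le\frac12$. Since $v$ is bounded, it suffices to show that $\int v^{\alpha+4\ep}g<\infty$ implies $\int v^\alpha g<\infty$, for $\alpha\in[\alpha',\alpha'']$. For $k\ge3$ take
\[
\phi(s)=\min\big\{(s-2)_+,\,1,\,e^{-\ep(s-k)}\big\},
\]
which is admissible by dominated convergence. For $s>3$ we have $|\phi'|\le\ep\phi$, so this region can be absorbed into the left-hand side. What remains is independent of $k$, and we let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We now combine the preceding lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
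Call $t\in[0,1)$ \emph{good} if $\int v_t^{\alpha_0}|A|^4<\infty$. Letting the cutoff exhaust $\Sigma$ in Lemma~\ref{lem:three}(i), we see that $t$ is good as soon as $\int v_t^{\alpha_0}Y^2<\infty$.

\smallskip
\noindent{\bf Step 1.} The harmonic case.

The flux of $v_0$ through its regular level sets is constant. By the coarea formula, $\int v_0^{\alpha_1}Y<\infty$, because $\alpha_1>1$. As $Y$ is bounded, $\int v_0^{\alpha_1}Y^2<\infty$. Lemmas~\ref{lem:three}(i) and~\ref{lem:continuation}, with $g=Y^2$, lower the exponent to $\alpha_0$. Thus $0$ is good.

\smallskip
\noindent{\bf Step 2.} Raising the coupling.

Fix $t_2\in(t_1,1)$, and define $\theta_0>0$ by $\frac23(1-\theta_0)=\alpha_0$. Let $t<t_1$ be good, and let $t'=(1-\theta)t+\theta t_2$ with $0\le\theta\le\theta_0$. By \eqref{eq:logconvex} we have $v_{t'}^{2/3}\le Cv_t^{\alpha_0}$. Hence $v=v_{t'}$ satisfies $\int v^{2/3}X^2<\infty$. It also satisfies $\int v^2Y^2\le C\int|\nabla v|^2<\infty$.

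By Lemmas~\ref{lem:three}(ii) and~\ref{lem:continuation}, $\int v^{2/3}Y^2<\infty$. By Lemmas~\ref{lem:three}(i) and~\ref{lem:continuation}, $\int v^{\alpha_0}Y^2<\infty$. So $t'$ is good. After finitely many such steps, we find that $t_1$ is good.

\smallskip
\noindent{\bf Step 3.} Removing the weight.

For $v=v_{t_1}$ we have just shown that $\int v^{\alpha_0}(X^2+Y^2)<\infty$. Lemmas~\ref{lem:three}(iii) and~\ref{lem:continuation}, with $g=XY$, give $\int XY<\infty$. Then Lemma~\ref{lem:three}(iii) with $\alpha=0$ gives $\int_\Sigma|A|^4<\infty$. Since $|A|$ is bounded, \eqref{eq:finite} follows.

\smallskip
\noindent{\bf Step 4.} The embedded case.

The first inequality in \eqref{eq:comparable} is the Cwikel--Lieb--Rozenblum bound of \cite{Tys89,BB90}. For the second, apply Theorem~\ref{thm:index} to $\ep\Sigma$ with $D=\R^7$, and let $\ep\to0$. This gives, with $C$ universal,
\[
\int_\Sigma|A|^6\chi^6\le C\ind(\Sigma)+C\int_\Sigma|\nabla\chi|^6.
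\]
By Step 3 and Remark~\ref{rem:anderson}, $\Area(\Sigma\cap B_\varrho)\le\Lambda\varrho^6$ for some $\Lambda$ and all $\varrho>0$. Let $\chi$ equal $1$ in $B_\varrho$, vanish outside $B_{\varrho^2}$, and be affine in $\log|x|$ in between. Then $\int|\nabla\chi|^6\le C\Lambda(\log\varrho)^{-5}$ for large $\varrho$. Letting $\varrho\to\infty$ completes the proof.
\end{proof}

\begin{remark}\label{rem:bernstein}
The main theorem of \cite{HLW26} entered only through the boundedness of $|A|$, and this use can be avoided. Let $\Sigma$ be complete and stable, with bounded curvature. Steps 1--3 and Remark~\ref{rem:anderson} give Euclidean area growth, and Theorem~\ref{thm:SSY} with the cutoff of Step 4 gives $A\equiv0$. The curvature estimate then follows by the usual point-picking argument.
\end{remark}

\begin{thebibliography}{CLMS24}

\bibitem[And84]{And84} M.~T. Anderson, \emph{The compactification of a minimal submanifold in Euclidean space by the Gauss map}, IH\'ES preprint (1984).

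\bibitem[And12]{And12} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

\bibitem[BB90]{BB90} P. B\'erard and G. Besson, \emph{Number of bound states and estimates on some geometric invariants}, J. Funct. Anal. 94 (1990).

\bibitem[Bel25]{Bel25} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025).

\bibitem[Bre15]{Bre15} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015).

\bibitem[BS18]{BS18} R. Buzano and B. Sharp, \emph{Qualitative and quantitative estimates for minimal hypersurfaces with bounded index and area}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[Can26]{Can26} R. Caniato, \emph{Topology, Morse index, and area of minimal surfaces in three-manifolds}, arXiv:2609.32001.

\bibitem[CL58]{CL58} S.-S. Chern and R.~K. Lashof, \emph{On the total curvature of immersed manifolds, II}, Michigan Math. J. 5 (1958).

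\bibitem[CL24]{CL24} O. Chodosh and C. Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. 233 (2024).

\bibitem[CLMS24]{CLMS24} O. Chodosh, C. Li, P. Minter and D. Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

\bibitem[CM23]{CM23} O. Chodosh and D. Maximo, \emph{On the topology and index of minimal surfaces II}, J. Differential Geom. 123 (2023).

\bibitem[Col12]{Col12} T.~H. Colding, \emph{New monotonicity formulas for Ricci curvature and applications. I}, Acta Math. 209 (2012).

\bibitem[CT94]{CT94} S.-Y. Cheng and J. Tysk, \emph{Schr\"odinger operators and index bounds for minimal submanifolds}, Rocky Mountain J. Math. 24 (1994).

\bibitem[FC85]{FC85} D. Fischer-Colbrie, \emph{On complete minimal surfaces with finite Morse index in three manifolds}, Invent. Math. 82 (1985).

\bibitem[FFS26]{FFS26} X. Fern\'andez-Real, E. Florit-Simon and J. Serra, \emph{Improvement of flatness in annuli}, arXiv:2605.11110.

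\bibitem[Gul86]{Gul86} R. Gulliver, \emph{Index and total curvature of complete minimal surfaces}, Proc. Sympos. Pure Math. 44 (1986).

\bibitem[HLW26]{HLW26} H. Hong, H. Li and G. Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem[HS85]{HS85} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).

\bibitem[IT01]{IT01} J. Itoh and M. Tanaka, \emph{The Lipschitz continuity of the distance function to the cut locus}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem[Li26]{Li26} J. Li, \emph{Catenoid-sharp index--topology estimates for minimal hypersurfaces}, arXiv:2609.03424.

\bibitem[Maz24]{Maz24} L. Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem[MS73]{MS73} J.~H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).

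\bibitem[Son23]{Son23} A. Song, \emph{Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces}, Duke Math. J. 172 (2023).

\bibitem[SS81]{SS81} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem[SSY75]{SSY75} R. Schoen, L. Simon and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975).

\bibitem[Tys89]{Tys89} J. Tysk, \emph{Finiteness of index and total scalar curvature for minimal hypersurfaces}, Proc. Amer. Math. Soc. 105 (1989).

\end{thebibliography}

\end{document}
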